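\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate,hyperref}

\newcommand{\BB}{\mathsf B}
\newcommand{\CC}{\mathsf C}
\newcommand{\DD}{\mathsf D}
\newcommand{\QQ}{\mathsf Q}
\newcommand{\zero}{\mathbf 0}
\newcommand{\one}{\mathbf 1}
\newcommand{\two}{\mathbf 2}
\newcommand{\res}{\upharpoonright}
\newcommand{\Qp}[1]{\llbracket #1\rrbracket}
\newcommand{\ap}[1]{\langle #1\rangle}
\newcommand{\SSP}{\mathsf{SSP}}
\newcommand{\ON}{\mathsf{ON}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\MK}{\mathrm{MK}}
\newcommand{\RA}{\mathrm{RA}}
\newcommand{\MP}{\mathrm{MP}}
\newcommand{\MM}{\mathrm{MM}}
\newcommand{\BMM}{\mathrm{BMM}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Coll}{Coll}
\DeclareMathOperator{\sg}{sg}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
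\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Resurrection below a Woodin Cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Audrito and Viale proved that the iterated resurrection axiom $\RA_\omega(\SSP)$ makes the theory of $H_{\omega_2}$ invariant under the stationary set preserving forcings that preserve the axiom. They obtained its consistency from a Mahlo limit of supercompact cardinals. We show that this axiom, and even the long resurrection axiom $\RA_\infty(\SSP)$, is strictly weaker in consistency strength than one Woodin cardinal.

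The proof uses strong cardinals to iterate stationary set preserving forcings which need not be semiproper. The same method forces $\BMM^{++}$ from an inaccessible limit of strong cardinals. This refutes Schindler's conjecture that Bounded Martin's Maximum yields an inner model with a Woodin cardinal. It also forces Woodin's axiom $(*)$ from less than a Woodin limit of Woodin cardinals.
\end{abstract}

\section{Introduction}

A forcing axiom is usually proved consistent by iterating the forcings it speaks about, so its cost in large cardinals depends on how hard these forcings are to iterate. Proper and semiproper forcings have iteration theorems in $\ZFC$. Their bounded forcing axioms, their resurrection axioms, and the resulting generic absoluteness for $H_{\omega_2}$ all lie below a Mahlo cardinal. The class $\SSP$ of forcings preserving stationary subsets of $\omega_1$ has no such theorem: by a result of Shelah \cite{Sh}, an $\omega$-sequence of such forcings can collapse $\omega_1$. The standard remedy is to collapse a supercompact or strongly compact cardinal, after which every forcing in $\SSP$ is semiproper \cite{FMS,Sh}. The known results reflect this.

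\begin{itemize}
\item Audrito and Viale \cite{AV} iterated the resurrection axioms of Hamkins and Johnstone \cite{HJ}. They showed that $H_{\omega_2}\prec H_{\omega_2}^{\BB}$ whenever $\RA_\omega(\SSP)$ holds and is forced by $\BB\in\SSP$. They proved the axioms $\RA_\alpha(\SSP)$ consistent relative to a Mahlo limit of supercompact cardinals, and asked for the strength of the stronger axiom $\RA_\infty$.

\item Tsaprounis \cite{Ts} derived the non-iterated axiom $\RA(\SSP)$ from $\MM^{++}$ and class many Woodin cardinals. The bounded category forcing axioms of Asper\'o and Viale \cite{AsV} strengthen the iterated axioms. For $\SSP$ they too are obtained from supercompact cardinals.

\item Ikegami and Trang \cite{IT} forced the maximality principle $\MP(\SSP)$ from class many strongly compact cardinals and an inaccessible $\kappa$ with $V_\kappa\prec V$. Lietz \cite{Li} proved an iteration theorem for $\omega_1$-preserving forcings, in which the strong reflection principle is forced at successor steps.

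\item Bounded Martin's Maximum ($\BMM$) follows from $\RA_1(\SSP)$ and from $\MP(\SSP)$. Woodin \cite[Thm.~10.99]{Wo} obtained it in a $\mathbb P_{\max}$ extension of a model of determinacy, which requires infinitely many Woodin cardinals. Schindler \cite{Sc} showed that under $\BMM$ every set lies in an inner model with a strong cardinal. He conjectured that $\BMM$ gives an inner model with a Woodin cardinal.
\end{itemize}

We work, as in \cite{AV}, over the Morse--Kelley theory $\MK$ with global choice. Our main result removes the supercompact cardinals.

\begin{maintheorem}
Let $\delta$ be a Woodin cardinal. Then for every $\BB\in\SSP\cap V_\delta$ there is $\CC\leq_\SSP\BB$ in $V_\delta$ which forces
\[
V_{\delta+1}\models\MK+\RA_\infty(\SSP)+\MP(\SSP).
\]
In particular $\RA_\infty(\SSP)$ and all the axioms $\RA_\alpha(\SSP)$ are strictly weaker in consistency strength than a Woodin cardinal.
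\end{maintheorem}

For bounded forcing axioms the construction needs less.

\begin{theorem*}
Let $\kappa$ be an inaccessible limit of strong cardinals. Then some forcing in $\SSP$ forces $\kappa=\omega_2$ and $\BMM^{++}$. If there are also class many Woodin cardinals, it forces Woodin's axiom $(*)$.
\end{theorem*}

Thus Schindler's conjecture is false (Corollary~\ref{cor:schindler}). The statement on $(*)$ relies on the work of Asper\'o and Schindler \cite{AS}, who showed that $(*)$ can be forced from a supercompact cardinal.

The idea is the following. Suppose that we wish to force $\phi$, and that some $\CC\in\SSP$ does so after first collapsing $2^\nu$ to $\omega_1$, where $\nu$ is strong. Rather than forcing with $\CC$, we reflect it below $\nu$ and force with the lottery sum of its reflections. A countable model may have no semigeneric condition for a given reflection. It does have one for \emph{almost every} reflection, with respect to the measure derived from $\CC$. Hence the lottery sum is semiproper modulo a $\nu$-complete ideal. We then iterate in the style of Prikry forcing, so that each condition settles only finitely many of the lotteries.

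The reflection step is related to the way antichains are caught in the proofs that a Woodin cardinal gives a saturated ideal or a well-founded stationary tower \cite{La,Wo}. The iteration combines Magidor's iteration of Prikry forcings \cite{Ma} with the Boolean algebraic form of revised countable support \cite{Fu,VAS}. Supports of this mixed kind are due to Shelah, who uses finite apure, revised countable pure, and Easton very pure supports in \cite[Ch.~XIV]{Sh} and \cite{Sh311}. We prove the version that we need from the beginning.

We do not obtain an equiconsistency. The best lower bound that we know for all these axioms is Schindler's.

Section~\ref{sec:backgrounds} recalls the axioms and the large cardinals involved. Section~\ref{sec:max} reduces resurrection to maximality. Section~\ref{sec:step} treats a single step of the iteration, and Section~\ref{sec:iteration} proves the iteration theorem. The consistency proofs are in Section~\ref{sec:consistency}, and Section~\ref{sec:open} discusses the remaining gap.

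\subsection{Notation}

The letters $\BB,\CC,\DD,\QQ$ denote complete Boolean algebras, and we identify a poset with its completion. We write $b-c$ for $b\wedge\neg c$. The notation $\CC\leq_\SSP\BB$ means that $\BB$ is a complete subalgebra of $\CC$ and forces $\CC/\dot G\in\SSP$. The \emph{lottery sum} $\prod A$ of a set $A$ of algebras is their product with pointwise operations. It belongs to $\SSP$ if $A\subseteq\SSP$, and it forces whatever all members of $A$ force.

Throughout, $\omega_1$ is that of $V$, and $\BB$ \emph{collapses} $\nu$ if it forces $|\nu|\leq|\omega_1|$. We use $\theta$ for a sufficiently large regular cardinal. For countable $X$ with $X\cap\omega_1$ an ordinal we put $\delta_X=X\cap\omega_1$.

We let $\Tr$ be the first-order satisfaction class of $V$, which exists in $\MK$. Formulae are first-order, and in $\MK$ we quantify over them by means of $\Tr$. Finally, $\Diamond\phi$ says that some algebra in $\SSP$ forces $\phi$, and $\Box\phi$ is $\neg\Diamond\neg\phi$. Since $\SSP$ contains $\two$ and is closed under restrictions and two-step iterations, $\Box\phi$ implies both $\phi$ and $\Box\Box\phi$.

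\section{Backgrounds}\label{sec:backgrounds}

\subsection{Resurrection and maximality}

\begin{definition}[Audrito, Viale \cite{AV}]
The \emph{long resurrection game} starts from $\CC_0=\two$. In round $n$, Player~I plays $\BB_{n+1}\leq_\SSP\CC_n$. Player~II answers with $\CC_{n+1}\leq_\SSP\BB_{n+1}$ such that $H_{\omega_2}^{\CC_n}\prec H_{\omega_2}^{\CC_{n+1}}$, and wins if she can answer in all $\omega$ rounds.\footnote{In \cite{AV} a move may also pass below a condition. This does not affect our arguments.} The axiom $\RA_\infty(\SSP)$ says that II has a winning strategy.
\end{definition}

The axiom $\RA_\alpha(\SSP)$ is defined by the same game, except that Player~I must also play a decreasing sequence of ordinals below $\alpha$, and loses when he cannot. So $\RA_\infty(\SSP)$ implies $\RA_\alpha(\SSP)$ for every $\alpha$.

\begin{definition}[Stavi, V\"a\"an\"anen \cite{SV}; Hamkins \cite{Ha}]
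The \emph{maximality principle} $\MP(\SSP)$ says that $\Diamond\Box\phi(a)$ implies $\phi(a)$, for every formula $\phi$ and every $a\in H_{\omega_2}$.
\end{definition}

Recall also that $\BMM^{++}$ says that $(H_{\omega_2},\in,\NS_{\omega_1})$ is $\Sigma_1$-elementary in the corresponding structure of every $\SSP$ extension. It implies $\BMM$.

\subsection{Strong cardinals}

Let $A$ be a class. A cardinal $\nu$ is \emph{$A$-strong} if for every $\lambda$ there is an extender embedding $j:V\to M$ with critical point $\nu$ such that
\[
j(\nu)>\lambda,\qquad V_\lambda\subseteq M,\qquad j(A\cap V_\nu)\cap V_\lambda=A\cap V_\lambda .
\]
If $\delta$ is Woodin, then $V_{\delta+1}$ satisfies that for every class $A$ there is an $A$-strong cardinal \cite[Thm.~26.14]{Ka}. The same assertion for definable classes is the first-order scheme ``$\ON$ is Woodin''.

\begin{lemma}\label{lem:woodin}
Assume that for every class $A$ there is an $A$-strong cardinal. Then for every $A$ there are class many inaccessible limits of $A$-strong cardinals. The same holds with ``definable class'' in place of ``class''.
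\end{lemma}
\begin{proof}
A cardinal which is strong for $(A\times\{0\})\cup\{(\eta,1)\}$ is $A$-strong and larger than $\eta$. So the class $S$ of $A$-strong cardinals is proper, and so is the class of $S$-strong cardinals. If $\nu$ is $S$-strong, then $j(S\cap\nu)$ has elements above $\nu$ for a suitable $j$. Hence $S\cap\nu$ is unbounded in $\nu$.
\end{proof}

\begin{lemma}\label{lem:reflect}
Let $G$ be $V$-generic for $\BB\in V_\nu$, and let $D$ be a class defined in $V[G]$ from parameters of rank below $\nu$. Assume that in $V$ either $\nu$ is $\Tr$-strong, or $\nu$ is strong and the definition of $D$ is $\Sigma_2$. Then for every $x\in D$ there is an elementary $j:V[G]\to M[G]$, definable in $V[G]$ and with critical point $\nu$, such that $x\in j(D\cap V[G]_\nu)$.
\end{lemma}
\begin{proof}
The class $D'=\{(b,\dot y):b\Vdash\dot y\in D\}$ is definable in $V$ from parameters in $V_\nu$, and it is $\Sigma_2$ if $D$ is. Fix $(b,\dot x)\in D'$ such that $b\in G$ and $\dot x$ names $x$.

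There is $j:V\to M$ with critical point $\nu$ and $(b,\dot x)\in j(D'\cap V_\nu)$. In the first case this holds because $D'$ is a section of $\Tr$ at parameters fixed by $j$. In the second case, take $V_\lambda\prec_2V$ containing $(b,\dot x)$ and the parameters, and take $j$ with $V_\lambda\subseteq M$ and $j(\nu)>\lambda$. The $\Sigma_2$ statement $(b,\dot x)\in D'$ then holds in $M$.

Since $\BB\in V_\nu$, the embedding lifts to $V[G]\to M[G]$, and the lift is as required.
\end{proof}

\subsection{Stationary sets and collapses}

\begin{lemma}\label{lem:collapse}
Let $\lambda\geq\omega_1$ and $\CC=(\Coll(\omega_1,\lambda)\res p)\ast\dot\BB$, where $\dot\BB$ is forced to be in $\SSP$. Then $\CC$ preserves the stationary subsets of $[Z]^\omega$ whenever $|Z|\leq\lambda$.
\end{lemma}
\begin{proof}
We may assume that $Z$ is uncountable. A stationary $T\subseteq[Z]^\omega$ remains stationary after the collapse, which is proper. In that extension write $Z$ as the union of a continuous chain $\ap{Z_i:i<\omega_1}$ of countable sets. There and in any further $\omega_1$-preserving extension, $T$ is stationary iff $\{i:Z_i\in T\}$ is. The forcing $\dot\BB$ preserves the stationarity of the latter set.
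\end{proof}

\section{Maximality and absoluteness}\label{sec:max}

We shall obtain the resurrection axioms from $\MP(\SSP)$. The next proof is Robinson's infinite forcing \cite{Ro} applied to generic extensions, and we claim no novelty for it. See \cite{AsV,FGP} for related arguments.

\begin{theorem}\label{thm:abs}
Assume that $\MP(\SSP)$ holds and is forced by $\BB\in\SSP$. Then $H_{\omega_2}\prec H_{\omega_2}^\BB$.
\end{theorem}
\begin{proof}
Define $\phi^*$ by recursion. Let $\phi^*=\phi$ for atomic $\phi$, and
\[
(\phi\wedge\psi)^*=\phi^*\wedge\psi^*,\qquad(\exists x\,\phi)^*=\exists x\in H_{\omega_2}\ \phi^*,\qquad(\neg\phi)^*=\Box\neg\phi^*.
\]
By induction, $\phi^*(\vec a)$ implies $\Box\phi^*(\vec a)$ for $\vec a\in H_{\omega_2}$. So in a model of $\MP(\SSP)$, $\Diamond\phi^*(\vec a)$ implies $\phi^*(\vec a)$. In other words, $(\neg\phi)^*(\vec a)$ is equivalent to $\neg\phi^*(\vec a)$. A second induction shows that in such a model $\phi^*(\vec a)$ holds iff $H_{\omega_2}\models\phi(\vec a)$. Since $\phi^*(\vec a)$ persists from $V$ to $V^\BB$, everything true in $H_{\omega_2}$ is true in $H_{\omega_2}^\BB$.
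\end{proof}

\begin{corollary}\label{cor:ra}
Assume that the algebras forcing $\MP(\SSP)$ are dense in $(\SSP,\leq_\SSP)$. Then every $\CC\in\SSP$ which forces $\MP(\SSP)$ forces $\RA_\infty(\SSP)$.
\end{corollary}
\begin{proof}
Let $G$ be generic for $\CC$. The density assumption holds in $V[G]$: given a name $\dot\BB$ for an algebra in $\SSP$, take $\DD\leq_\SSP\CC\ast\dot\BB$ forcing $\MP(\SSP)$ and pass to $\DD/G$. In $V[G]$, let Player~II answer $\BB_{n+1}$ with the least $\CC_{n+1}\leq_\SSP\BB_{n+1}$ forcing $\MP(\SSP)$, in a fixed global well-order. This move is legal by Theorem~\ref{thm:abs}, applied in the extension by $\CC_n$.
\end{proof}

\section{Semiproperness modulo an ideal}\label{sec:step}

Let $N(\BB)$ be the set of sequences $\tau=\ap{\tau_i:i<\omega_1}$ of pairwise disjoint elements of $\BB$ with supremum $\one$. We regard these as names for ordinals below $\omega_1$. For countable $X$ put
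\[
\sg(\BB,X)=\bigwedge_{\tau\in X\cap N(\BB)}\ \bigvee_{i<\delta_X}\tau_i .
\]
If $\BB\in X\prec H_\theta$, this is the Boolean value of $X[\dot G]\cap\omega_1=\delta_X$.

\begin{definition}
Let $I$ be a proper ideal on $\BB$, closed under suprema of size $\omega_1$. We say that $\BB$ is \emph{semiproper modulo $I$} if for every $b\notin I$ we have $b\wedge\sg(\BB,X)\notin I$ for club many countable $X\subseteq\omega_1\cup N(\BB)$.
\end{definition}

As usual, it is equivalent to require this for club many countable $X\prec H_\theta$, or for all those which contain $\BB$, $I$ and $b$. Semiproperness modulo $\{\zero\}$ is ordinary semiproperness.

\begin{lemma}\label{lem:hom}
Let $h:\QQ\to\CC$ be a Boolean homomorphism preserving suprema of size $\omega_1$. Assume that $\CC$ preserves the stationary subsets of $[\omega_1\cup N(\QQ)]^\omega$. Then $\QQ$ is semiproper modulo $\ker h$.
\end{lemma}
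\begin{proof}
Suppose that $h(b)>\zero$ and that the set $T$ of countable $X\subseteq\omega_1\cup N(\QQ)$ with $h(b\wedge\sg(\QQ,X))=\zero$ is stationary. Let $H$ be generic for $\CC$ with $h(b)\in H$. For $\tau\in N(\QQ)$ we have $\bigvee_ih(\tau_i)=\one$, so there is $F(\tau)<\omega_1$ with $h(\tau_{F(\tau)})\in H$. Since $T$ is stationary in $V[H]$, some $X\in T$ is closed under $F$. As $X\in V$,
\[
h(b\wedge\sg(\QQ,X))=h(b)\wedge\bigwedge_{\tau\in X\cap N(\QQ)}\ \bigvee_{i<\delta_X}h(\tau_i)\in H.
\]
This contradicts $X\in T$.
\end{proof}

The next proposition is the source of all our results. It does not require $j[2^\nu]\in M$, which is why strong cardinals can replace supercompact ones.

\begin{proposition}\label{prop:step}
Let $j:V\to M$ be elementary with critical point $\nu$, and let $A\subseteq V_\nu$ be a set of complete Boolean algebras. Assume that some $\CC\in j(A)$ is, in $V$, a complete Boolean algebra preserving the stationary subsets of $[2^\nu]^\omega$. Then $\QQ=\prod A$ is semiproper modulo some ideal.
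\end{proposition}
\begin{proof}
Put $h(q)=j(q)(\CC)$ for $q\in\QQ$. Operations and suprema in $\QQ$ are pointwise, and $j(\ap{q_i:i<\omega_1})=\ap{j(q_i):i<\omega_1}$. Hence $h:\QQ\to\CC$ is a homomorphism preserving suprema of size $\omega_1$. Since $|\omega_1\cup N(\QQ)|\leq2^\nu$, Lemma~\ref{lem:hom} applies.
\end{proof}

\section{Prikry-type iterations}\label{sec:iteration}

We now show that forcings in $\SSP$ which are semiproper modulo ideals can be iterated. We follow the algebraic treatment of \cite{Fu,VAS}, with the usual retractions replaced by maps that disregard the ideals. If all the ideals are trivial, the construction is a revised countable support iteration.

\subsection{Pure retractions and pure systems}

\begin{definition}
Let $\BB$ be a complete subalgebra of $\CC$. A \emph{pure retraction} is a map $\rho:\CC\to\BB$ which preserves suprema of size at most $\omega_1$ and satisfies $\rho(\one)=\one$ and $\rho(b\wedge c)=b\wedge\rho(c)$ for all $b\in\BB$ and $c\in\CC$.
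\end{definition}

If $G$ is generic for $\BB$, then $I_\rho=\{c/G:\rho(c)\notin G\}$ is a proper ideal on $\CC/G$, closed in $V[G]$ under suprema of size $\omega_1$. Conversely, a name $\dot I$ for such an ideal gives the pure retraction $\rho(c)=\Qp{c/\dot G\notin\dot I}$. The following facts are immediate from this description.
\begin{enumerate}[(R1)]
\item If $\{a_k\}$ is an antichain of $\BB$, then $\rho(\bigvee_ka_k\wedge c_k)=\bigvee_ka_k\wedge\rho(c_k)$.
\item If $\BB$ collapses $\nu$, then $\rho$ preserves suprema of size $\nu$.
\item If $\rho(c-d)=\zero$, then $\rho(c\wedge d)=\rho(c)$.
\end{enumerate}

We call $\rho$ \emph{semiproper} if $\BB$ preserves $\omega_1$ and forces that $\CC/\dot G$ is semiproper modulo $I_\rho$. In that case, for every countable $X\prec H_\theta$ with $\rho,c\in X$,
\begin{equation}\label{eq:sg}
\rho(c\wedge\sg(\CC,X))=\rho(c)\wedge\sg(\BB,X).
\end{equation}
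Indeed, $\leq$ follows from $\sg(\CC,X)\leq\sg(\BB,X)$. If the right side is in $G$, then $X[G]\prec H_\theta^{V[G]}$, $\delta_{X[G]}=\delta_X$, and $c/G\in X[G]\setminus I_\rho$. So $c/G\wedge\sg(\CC/G,X[G])\notin I_\rho$. This element lies below $(c\wedge\sg(\CC,X))/G$, and hence the left side is in $G$.

Now consider an increasing sequence $\ap{\BB_\xi:\xi<\lambda}$, with each algebra a complete subalgebra of the later ones, and maps $\rho_\xi:\bigcup_{\eta<\lambda}\BB_\eta\to\BB_\xi$. Assume that for $\xi\leq\eta<\lambda$:
\begin{enumerate}[(S1)]
\item $\rho_\xi\res\BB_\eta$ is a pure retraction, and $\rho_\xi\circ\rho_\eta=\rho_\xi$;
\item $\BB_\eta$ collapses $|\BB_\xi|$ if $\xi<\eta$.
\end{enumerate}

\begin{definition}
Let $\alpha\leq\lambda$ be a limit ordinal. A \emph{thread} from $\zeta$ to $\alpha$ is a decreasing sequence $p=\ap{p_\gamma:\zeta\leq\gamma<\alpha}$ with $p_\gamma\in\BB_\gamma$ and $\rho_\gamma(p_{\gamma'})=p_\gamma$ for $\gamma\leq\gamma'$. It is
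\begin{itemize}
\item \emph{large} if $\rho_\gamma(\neg p_{\gamma'})=\neg p_\gamma$ for all $\gamma\leq\gamma'$ in its domain;
\item \emph{admissible} if the thread $\ap{p_\gamma-\Qp{\cof(\alpha)=\omega}_{\BB_\zeta}:\zeta\leq\gamma<\alpha}$ is large.
\end{itemize}
If $\alpha<\lambda$, we put $\bar p=\bigwedge_\gamma p_\gamma\in\BB_\alpha$.
\end{definition}

A decreasing sequence with $p_\gamma\in\BB_\gamma$ which satisfies the identity defining largeness is automatically a thread, because $\rho_\gamma(c)\vee\rho_\gamma(\neg c)=\one$. Constant threads are large, and final segments of admissible threads are admissible. By (R3), the pointwise meet of an admissible thread and a large one is admissible on their common domain. If no $\BB_\gamma$ with $\gamma<\alpha$ can make $\cof(\alpha)$ countable, then every admissible thread to $\alpha$ is large.

\begin{definition}
A sequence as above is a \emph{pure system} if the following hold for every limit $\alpha<\lambda$, where $p$ ranges over the admissible threads to $\alpha$.
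\begin{enumerate}[(L1)]
\item $\rho_\gamma(\bar p)=p_\gamma$ for all $\gamma\in\dom p$.
\item The non-zero elements $\bar p$ are dense in $\BB_\alpha$.
\item For all sufficiently large $\eta<\alpha$, every $b\in\BB_\alpha$ satisfies
\[
\rho_\eta(b)=\bigvee\{\rho_\eta(\bar p):\bar p\leq b\}.
\]
\end{enumerate}
\end{definition}

From (L1) and (L2) we get:
\begin{itemize}
\item[(P)] If $\alpha$ is a limit and $b\in\BB_\alpha$ is non-zero, then $\rho_\gamma(b)>\zero$ for all sufficiently large $\gamma<\alpha$.
\end{itemize}

\begin{remark}\label{rem:quotient}
If $G$ is generic for $\BB_\xi$, then the algebras $\BB_\eta/G$ for $\eta\geq\xi$, with the maps $c/G\mapsto\rho_\eta(c)/G$, form a pure system in $V[G]$. To see this, note that every name for an element of $\BB_\eta/\dot G$ is represented by an element of $\BB_\eta$. So every ordinal-indexed sequence of such elements in $V[G]$ is the image of a sequence in $V$, and the quotient map preserves its supremum. Admissible threads are mapped to admissible threads. Conversely, every admissible thread of $V[G]$ arises in this way: take a representing sequence and meet it with an element of $G$ which forces admissibility. Each clause of the definition therefore passes to the quotient.
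\end{remark}

For $c\in\BB_\beta$ and $\eta\leq\beta$ put
\[
c^{\wedge\eta}=\bigwedge_{\eta\leq\gamma\leq\beta}\rho_\gamma(c),\qquad c^{\vee\eta}=\bigvee_{\eta\leq\gamma\leq\beta}\rho_\gamma(c).
\]
These elements do not depend on $\beta$, and $c^{\wedge\eta}\leq c\leq c^{\vee\eta}$.

\begin{lemma}\label{lem:basic}
The following hold in a pure system of length $\lambda$.
\begin{enumerate}[(a)]
\item If $r$ is a large thread to $\alpha<\lambda$, then $\rho_\gamma(\neg\bar r)=\neg r_\gamma$ for all $\gamma\in\dom r$.
\item If $\eta\leq\gamma$, then $\rho_\gamma(c^{\wedge\eta})=(\rho_\gamma c)^{\wedge\eta}$ and $\rho_\gamma(c^{\vee\eta})=(\rho_\gamma c)^{\vee\eta}$.
\item Let $\xi_0<\xi_1<\cdots$ have supremum $\beta<\lambda$, and let $q_n\in\BB_{\xi_n}$ satisfy $\rho_{\xi_n}(q_{n+1})=q_n$. Then $\rho_{\xi_0}(\bigwedge_nq_n)=q_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The inequality $\geq$ is clear. By largeness and (S1), it suffices to prove $\leq$ for large $\gamma$, where (L3) applies. Let $p$ be admissible with $\bar p\leq\neg\bar r$, and take $\zeta\geq\gamma$ in $\dom p$. The meet of $p$ and $r$ is admissible and has infimum $\zero$, so $p_\zeta\wedge r_\zeta=\zero$ by (L1). Hence
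\[
\rho_\gamma(\bar p)=\rho_\gamma(p_\zeta)\leq\rho_\gamma(\neg r_\zeta)=\neg r_\gamma ,
\]
and (L3) gives the conclusion.

(b) We use induction on $\beta$ such that $c\in\BB_\beta$. The case $\gamma\geq\beta$ is trivial. Splitting at $\gamma$ gives
\[
c^{\wedge\eta}=(\rho_\gamma c)^{\wedge\eta}\wedge c^{\wedge\gamma},\qquad c^{\vee\eta}=(\rho_\gamma c)^{\vee\eta}\vee c^{\vee\gamma}.
\]
So (b) for a given $\gamma$ follows from
\begin{equation}\label{eq:max}
\rho_\gamma(c^{\wedge\gamma})=\rho_\gamma(c)=\rho_\gamma(c^{\vee\gamma}).
\end{equation}
Moreover, (b) for $\gamma<\beta$, together with the inductive hypothesis for $\rho_\gamma c$, gives \eqref{eq:max} for every $\eta\leq\gamma$ in place of $\gamma$. Thus it suffices to prove \eqref{eq:max} for cofinally many $\gamma<\beta$. If $\beta=\gamma+1$ this is immediate. So let $\beta$ be a limit, and let $\gamma$ be large enough for (L3).

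Let $p$ be admissible with $\bar p\leq c$, and take $\zeta\geq\gamma$ in $\dom p$. By (L1), $\bar p^{\wedge\gamma}=p_\zeta^{\wedge\gamma}\wedge\bar p$, and $\rho_\zeta$ maps this element to $p_\zeta^{\wedge\gamma}$. By induction,
\[
\rho_\gamma(c^{\wedge\gamma})\geq\rho_\gamma(p_\zeta^{\wedge\gamma})=\rho_\gamma(p_\zeta)=\rho_\gamma(\bar p).
\]
Now (L3) gives the first equality in \eqref{eq:max}.

For the second, put $r_\zeta=\neg(\rho_\zeta c)^{\vee\gamma}$ for $\gamma\leq\zeta<\beta$. By induction, $r$ is a large thread. We have $\rho_\zeta(\bar r\wedge c)\leq r_\zeta\wedge\rho_\zeta(c)=\zero$ for all these $\zeta$, so $\bar r\wedge c=\zero$ by (P). Hence $c^{\vee\gamma}=\neg\bar r$, and (a) gives $\rho_\gamma(c^{\vee\gamma})=\neg r_\gamma=\rho_\gamma(c)$.

(c) For $\xi_0\leq\gamma<\beta$ put $p_\gamma=(\rho_\gamma q_n)^{\wedge\xi_0}$, where $n$ is any index with $\xi_n\geq\gamma$. By (b) this is a thread, and it is admissible because $\cof(\beta)=\omega$. Since $\bar p\leq\bigwedge_nq_n\leq q_0=p_{\xi_0}$, the conclusion follows from (L1).
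\end{proof}

\subsection{Existence of limits}

\begin{proposition}\label{prop:limit}
Every pure system of limit length $\alpha$ extends to a pure system of length $\alpha+1$. If $\kappa>\alpha$ is inaccessible and the given algebras are in $V_\kappa$, then we can take $\BB_\alpha\in V_\kappa$.
\end{proposition}
\begin{proof}
Let $P$ be the set of non-zero admissible threads to $\alpha$, with $p\leq q$ iff $p_\gamma\leq q_\gamma$ for all large $\gamma$. Let $\BB_\alpha$ be the completion of $P$. The statement on size is clear.

Let $p\in P$ and $\gamma\in\dom p$, and let $b\leq p_\gamma$ be a non-zero element of $\BB_\gamma$. Then $\ap{b\wedge p_{\gamma'}:\gamma'\geq\gamma}$ is in $P$, since $\rho_\gamma(b\wedge p_{\gamma'})=b$. It follows that the constant threads embed $\BB_\gamma$ as a complete subalgebra of $\BB_\alpha$, and that $p_\gamma$ is the least element of $\BB_\gamma$ above $p$. Consequently $p$ is identified with $\bar p=\bigwedge_\gamma p_\gamma$, and (L2) holds.

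If $\cof(\alpha)\leq|\BB_\gamma|$ for some $\gamma<\alpha$, let $\xi=\gamma+1$, so that $\BB_\xi$ collapses $\cof(\alpha)$. Otherwise let $\xi=0$. In both cases, if $\xi\leq\eta\leq\eta'<\alpha$ and $\ap{a_\zeta:\eta'\leq\zeta<\alpha}$ is increasing in $\BB_{\eta'}$, then
\begin{equation}\label{eq:cont}
\rho_\eta\Bigl(\bigvee_\zeta a_\zeta\Bigr)=\bigvee_\zeta\rho_\eta(a_\zeta).
\end{equation}
In the first case this is (R2). In the second case the sequence is eventually constant.

For $b\in\BB_\alpha$ and $\zeta<\alpha$ put
\[
w_\zeta(b)=\bigvee\{p_\zeta:p\text{ is admissible from }\zeta\text{ and }\bar p\leq b\}.
\]
This supremum is attained. Indeed, write it as the supremum of an antichain $\{a_k\}$ of $\BB_\zeta$, where $a_k\leq p^k_\zeta$ and each $p^k$ is as in the definition. By (R1), $p_\gamma=\bigvee_ka_k\wedge p^k_\gamma$ defines an admissible thread from $\zeta$, and $\bar p\leq b$.

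It follows that $w_\zeta(b)\leq\rho_\zeta(w_{\zeta'}(b))$ for $\zeta\leq\zeta'$. So $\rho_\eta(w_\zeta(b))$ increases with $\zeta\geq\eta$. Define
\[
\rho_\eta(b)=\bigvee_{\eta\leq\zeta<\alpha}\rho_\eta(w_\zeta(b))\quad\text{for }\xi\leq\eta<\alpha,
\]
and $\rho_\eta(b)=\rho_\eta(\rho_\xi(b))$ for $\eta<\xi$. Let $\rho_\alpha$ be the identity.

For $a\in\BB_\zeta$ we have $w_\zeta(a)=a$ and $w_\zeta(a\wedge b)=a\wedge w_\zeta(b)$. For admissible $p$ and $\zeta\in\dom p$ we have $w_\zeta(\bar p)=p_\zeta$. Hence the new maps are monotone, extend the old ones, satisfy $\rho_\eta(a\wedge b)=a\wedge\rho_\eta(b)$ for $a\in\BB_\eta$, and satisfy (L1). They satisfy (L3) because $w_\zeta(b)$ is attained. By \eqref{eq:cont}, $\rho_\eta\circ\rho_{\eta'}=\rho_\eta$ for $\eta\leq\eta'$. These properties are all that the proofs of (P) and of Lemma~\ref{lem:basic}(a) use about $\BB_\alpha$, so both statements hold at $\alpha$.

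It remains to see that $\rho_\eta$ preserves suprema of size $\omega_1$. We may assume that $\eta\geq\xi$. Let $b=\bigvee_{i<\omega_1}b_i$, and put $v_\gamma=\bigvee_i\rho_\gamma(b_i)$ for $\eta\leq\gamma<\alpha$. Then $\rho_\gamma(v_{\gamma'})=v_\gamma$ for $\gamma\leq\gamma'$. By Lemma~\ref{lem:basic}(b) for the given system, $r_\gamma=\neg(v_\gamma^{\vee\eta})$ defines a large thread. For all $i$ and $\gamma$ we have $\rho_\gamma(\bar r\wedge b_i)\leq r_\gamma\wedge v_\gamma=\zero$, so $\bar r\wedge b_i=\zero$ by (P). Thus $b\leq\neg\bar r$, and
\[
\rho_\eta(b)\leq\rho_\eta(\neg\bar r)=\neg r_\eta=\bigvee_i\rho_\eta(b_i).
\]
The other inequality follows from monotonicity.
\end{proof}

\subsection{Preservation of stationary sets}

\begin{theorem}\label{thm:iteration}
Let $\ap{\BB_\xi:\xi<\lambda}$ be a pure system with $\BB_0\in\SSP$. Assume that $\BB_{\xi+1}\leq_\SSP\BB_\xi$ and that $\rho_\xi\res\BB_{\xi+1}$ is semiproper whenever $\xi+1<\lambda$. Then for all $\xi\leq\alpha<\lambda$, the retraction $\rho_\xi\res\BB_\alpha$ is semiproper and $\BB_\alpha\leq_\SSP\BB_\xi$.
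\end{theorem}
\begin{proof}
We use induction on $\alpha$. If $\rho_\gamma\res\BB_{\gamma'}$ is semiproper, then so is the induced retraction in the quotient system over any $\xi\leq\gamma$, since the same algebras and ideals appear in the extensions by $\BB_\gamma$.

Suppose that $\xi\leq\eta\leq\alpha$ and that $\rho_\xi\res\BB_\eta$ and $\rho_\eta\res\BB_\alpha$ are semiproper. In the quotient system over $\xi$, two applications of \eqref{eq:sg} give
\[
\rho_\xi(c\wedge\sg(\BB_\alpha,X))=\rho_\xi(\rho_\eta(c)\wedge\sg(\BB_\eta,X))=\rho_\xi(c)
\]
for club many $X$. So $\rho_\xi\res\BB_\alpha$ is semiproper. This settles the successor case. For a limit $\alpha$, it shows that semiproperness need only be proved for large $\xi<\alpha$.

\begin{description}
\item[Step 1: setting up the limit case.]
Take $\xi$ so large that (L3) holds at $\alpha$ for all $\eta\geq\xi$. If $\cof(\alpha)\leq|\BB_\gamma|$ for some $\gamma<\alpha$, take $\xi$ above such a $\gamma$. Pass to a generic extension by $\BB_\xi$ and to the quotient system (Remark~\ref{rem:quotient}), keeping the same notation. Now $\BB_\xi=\two$, and one of the following holds:
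\begin{enumerate}[(i)]
\item $\cof(\alpha)=\omega$;
\item $\cof(\alpha)=\omega_1$;
\item $\cof(\alpha)$ is uncountable and exceeds $|\BB_\gamma|$ for all $\gamma<\alpha$.
\end{enumerate}
The algebras below $\alpha$ preserve $\omega_1$ by induction. So in cases (ii) and (iii) all admissible threads to $\alpha$ are large.

Let $c\in\BB_\alpha$ with $\rho_\xi(c)=\one$, and let $X\prec H_\theta$ be countable and contain the system, $\alpha$ and $c$. We must show that $\rho_\xi(c\wedge\sg(\BB_\alpha,X))=\one$. Let $\beta=\sup(X\cap\alpha)$, so that $\beta=\alpha$ exactly in case (i). Choose $\xi=\xi_0<\xi_1<\cdots$ in $X$ cofinal in $\beta$. Enumerate $X\cap N(\BB_\alpha)$ as $\{\tau^n:n<\omega\}$, and put $s_n=\sg(\BB_{\xi_n},X)$.

\item[Step 2: the fusion.]
We define $c=c_0\geq c_1\geq\cdots$ in $X\cap\BB_\alpha$. Given $c_n$, we have $\rho_{\xi_n}(c_n)=\bigvee_{i<\omega_1}\rho_{\xi_n}(c_n\wedge\tau^n_i)$. By (L3) there is an antichain $A_n$ of $\BB_{\xi_n}$ with supremum $\rho_{\xi_n}(c_n)$, and for each $a\in A_n$ there are an ordinal $i_a<\omega_1$ and an admissible thread $p^a$ from some $\zeta_a$ to $\alpha$, such that
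\[
a\leq\rho_{\xi_n}(\bar p^a),\qquad\bar p^a\leq c_n\wedge\tau^n_{i_a}.
\]
Choose $A_n$ and the map $a\mapsto(i_a,p^a)$ in $X$, and put $c_{n+1}=\bigvee_{a\in A_n}a\wedge\bar p^a$. By (R1), $\rho_{\xi_n}(c_{n+1})=\rho_{\xi_n}(c_n)$. Now let
\[
q_n=s_n\wedge\bigwedge_{k\leq n}\rho_{\xi_k}(c_k)\in\BB_{\xi_n},\qquad q=\bigwedge_nq_n\in\BB_\beta .
\]
Then $q_0=\one$. By \eqref{eq:sg} and the inductive hypothesis,
\[
\rho_{\xi_n}\bigl(s_{n+1}\wedge\rho_{\xi_{n+1}}(c_{n+1})\bigr)=s_n\wedge\rho_{\xi_n}(c_{n+1})=s_n\wedge\rho_{\xi_n}(c_n).
\]
So $\rho_{\xi_n}(q_{n+1})=q_n$, and Lemma~\ref{lem:basic}(c) gives $\rho_\xi(q)=\one$.

\item[Step 3: $\rho_\beta(q-c_{n+1})=\zero$ for all $n$.]
Since $q\leq\bigvee A_n$, it suffices to fix $a\in A_n$ with $a\wedge q>\zero$ and show that $\rho_\beta((a\wedge q)-\bar p^a)=\zero$.

First, $\zeta_a<\beta$. This is trivial in case (i). In case (iii), $\sup\{\zeta_{a'}:a'\in A_n\}$ belongs to $X\cap\alpha$. In case (ii), fix a cofinal $e:\omega_1\to\alpha$ in $X$. The map $a'\mapsto\min\{i:e(i)>\zeta_{a'}\}$ on $A_n$ defines an element of $X\cap N(\BB_{\xi_n})$. As $a\wedge s_n>\zero$, its value at $a$ is below $\delta_X$, and so $\zeta_a<\beta$.

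For $k>n$ with $\xi_k\geq\zeta_a$ we have
\[
a\wedge q\leq a\wedge\rho_{\xi_k}(c_k)\leq a\wedge\rho_{\xi_k}(c_{n+1})\leq\rho_{\xi_k}(\bar p^a)=p^a_{\xi_k}.
\]
Therefore $a\wedge q\leq d$, where $d=\bigwedge_{\zeta_a\leq\gamma<\beta}p^a_\gamma$. In case (i), $d=\bar p^a$ and we are done.

In the other cases $p^a$ is large and $\beta<\alpha$. Then
\[
\rho_\gamma(d-p^a_\beta)\leq p^a_\gamma\wedge\rho_\gamma(\neg p^a_\beta)=\zero\quad\text{for }\zeta_a\leq\gamma<\beta,
\]
so $d\leq p^a_\beta$ by (P) at $\beta$. By Lemma~\ref{lem:basic}(a),
\[
\rho_\beta((a\wedge q)-\bar p^a)=(a\wedge q)-p^a_\beta=\zero .
\]

\item[Step 4: semiproperness.]
Put $q^*=q\wedge\bigwedge_nc_{n+1}\leq c$. By Step~3 and the preservation of countable suprema, $\rho_\beta(q^*)=q$. Hence $\rho_\xi(q^*)=\one$.

The map $a\mapsto i_a$ on $A_n$ also defines an element of $X\cap N(\BB_{\xi_n})$. So $i_a<\delta_X$ whenever $a\wedge q>\zero$, and hence $q\wedge c_{n+1}\leq\bigvee_{i<\delta_X}\tau^n_i$. Thus $q^*\leq c\wedge\sg(\BB_\alpha,X)$, as required.

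\item[Step 5: stationary sets.]
Now let $\xi<\alpha$ be arbitrary, and work again in the quotient system over $\xi$. Let $S\subseteq\omega_1$ be stationary, let $b\in\BB_\alpha$ be non-zero, and let $\dot f$ name a function from $\omega_1$ to $\omega_1$. By (P) there is $\zeta<\alpha$ with $\rho_\zeta(b)>\zero$. Take $G$ generic for $\BB_\zeta$ with $\rho_\zeta(b)\in G$.

In $V[G]$ the set $S$ is stationary by induction. Also $\BB_\alpha/G$ is semiproper modulo an ideal $I$ with $b/G\notin I$. Choose a countable $Y\prec H_\theta^{V[G]}$ containing all these objects, with $\delta_Y\in S$. Then $b/G\wedge\sg(\BB_\alpha/G,Y)$ is non-zero and forces that $\delta_Y$ is closed under $\dot f$. So some extension of $b$ forces that $S$ contains a closure point of $\dot f$. This shows that $\BB_\alpha$ preserves $\omega_1$ and the stationarity of $S$.\qedhere
\end{description}
\end{proof}

\subsection{Subsets of $\omega_1$ in the final model}

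The limit at an inaccessible stage is not a direct limit, so the usual chain condition argument is unavailable. The next proposition replaces it. For $G$ generic for $\BB_\kappa$, we write $G_\xi=G\cap\BB_\xi$.

\begin{proposition}\label{prop:tail}
Let $\kappa$ be inaccessible, and let $\ap{\BB_\xi:\xi\leq\kappa}$ be as in Theorem~\ref{thm:iteration}, with $|\BB_\xi|<\kappa$ for $\xi<\kappa$. If $G$ is generic for $\BB_\kappa$, then every subset of $\omega_1$ in $V[G]$ belongs to $V[G_\xi]$ for some $\xi<\kappa$. In particular $\kappa\geq\omega_2^{V[G]}$.
\end{proposition}
\begin{proof}
We first show that for every $b\in\BB_\kappa$ the set
\[
E_b=\{\gamma<\kappa:\cof(\gamma)=\omega_1\text{ and }\rho_\gamma(b)\wedge\rho_\gamma(\neg b)>\zero\}
\]
is non-stationary. Suppose otherwise. Admissible threads to $\kappa$, or to any $\gamma\in E_b$, are large. By (L2), choose for each $\gamma\in E_b$ a non-zero large thread $p^\gamma$ to $\gamma$ with $\bar p^\gamma\leq\rho_\gamma(b)\wedge\rho_\gamma(\neg b)$. By Fodor's lemma there are $\zeta<\kappa$ and a non-zero $a\in\BB_\zeta$ such that $p^\gamma_\zeta=a$ for all $\gamma$ in a stationary set $E\subseteq E_b$. We may take $\zeta$ large enough for (L3) at $\kappa$.

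Since $\rho_\zeta(b)\vee\rho_\zeta(\neg b)=\one$, we may assume by symmetry that $a\wedge\rho_\zeta(b)>\zero$. By (L3) there is a large thread $r$ to $\kappa$ with $\bar r\leq b$ and $a\wedge\rho_\zeta(\bar r)>\zero$. Take $\gamma\in E\cap\dom r$. By Lemma~\ref{lem:basic}(a),
\[
\bar p^\gamma\leq\rho_\gamma(\neg b)\leq\rho_\gamma(\neg\bar r)=\neg r_\gamma .
\]
The same lemma now gives $\rho_\zeta(\bar r)=\rho_\zeta(r_\gamma)\leq\rho_\zeta(\neg\bar p^\gamma)=\neg a$, a contradiction.

Let $\dot x$ name a subset of $\omega_1$, put $b_i=\Qp{i\in\dot x}$, and let $c\in\BB_\kappa$ be non-zero. By (P) and the first part, there is $\gamma<\kappa$ of cofinality $\omega_1$ which lies outside all the sets $E_{b_i}$ and satisfies $\rho_\gamma(c)>\zero$. Let $e_i$ be the symmetric difference of $b_i$ and $\rho_\gamma(b_i)$. Then $\rho_\gamma(e_i)=\rho_\gamma(b_i)\wedge\rho_\gamma(\neg b_i)=\zero$. Hence $\rho_\gamma(c-\bigvee_ie_i)=\rho_\gamma(c)>\zero$. So $c-\bigvee_ie_i$ is non-zero, and it forces $\dot x=\{i:\rho_\gamma(b_i)\in\dot G_\gamma\}$.
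\end{proof}

\section{Consistency strength}\label{sec:consistency}

All our upper bounds come from one construction. Its conclusion is a form of the recurrence axioms of Fuchino and Usuba (see \cite{FGP}): whatever can be forced over the final model was already true at an earlier stage. The version for strong cardinals is a theorem of $\ZFC$, and the version for $\Tr$-strong cardinals is a theorem of $\MK$.

\begin{theorem}\label{thm:recurrence}
Let $\kappa$ be an inaccessible limit of strong (respectively $\Tr$-strong) cardinals, and let $\BB\in\SSP\cap V_\kappa$. Then there is a pure system $\ap{\BB_\xi:\xi\leq\kappa}$ with $\BB_0=\BB$ and $\BB_\kappa\leq_\SSP\BB_\xi$ for all $\xi$, such that the following hold whenever $G$ is generic for $\BB_\kappa$.
\begin{enumerate}
\item $\kappa=\omega_2^{V[G]}$.
\item Let $\phi$ be a $\Sigma_2$ (respectively an arbitrary) formula, and let $a\in H_{\omega_2}^{V[G]}$. If $V[G]\models\Diamond\phi(a)$, then there is $\xi<\kappa$ such that $a\in H_{\omega_2}^{V[G_\xi]}$ and $V[G_\xi]\models\phi(a)$.
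\end{enumerate}
\end{theorem}
\begin{proof}
We build the system by recursion. We keep $\BB_\xi\in V_\kappa$ for $\xi<\kappa$ and maintain the hypotheses of Theorem~\ref{thm:iteration}. At limit stages we use Proposition~\ref{prop:limit}.

At stage $\xi$, a bookkeeping function gives a formula $\phi$ of the relevant kind and a $\BB_\xi$-name $\dot a\in V_\kappa$ for an element of $H_{\omega_2}$. Each $\BB_\eta$ has fewer than $\kappa$ such names up to equivalence. So we can arrange that every pair arising at a stage $\eta<\kappa$ is treated at some stage $\xi\geq\eta$.

Choose a strong (respectively $\Tr$-strong) $\nu<\kappa$ with $\xi,\BB_\xi,\dot a\in V_\nu$, and work in $V[G_\xi]$. Let $D$ be the class of algebras in $\SSP$ which collapse $|\BB_\xi|$ and $|\xi|$, and which force $\phi(a)$. It is definable from parameters of rank below $\nu$, and it is $\Sigma_2$ if $\phi$ is.

\begin{description}
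\item[Case 1.] Some $\CC\in D$ preserves the stationary subsets of $[2^\nu]^\omega$. Let $A=D\cap V[G_\xi]_\nu$. By Lemma~\ref{lem:reflect}, there is an embedding $j$ with critical point $\nu$ and $\CC\in j(A)$. By Proposition~\ref{prop:step}, $\QQ=\prod A$ is semiproper modulo an ideal $I$. Note that $\QQ\in D$.

\item[Case 2.] Otherwise, let $\QQ=\Coll(\omega_1,2^\nu)$ and $I=\{\zero\}$.
\end{description}

Back in $V$, put $\BB_{\xi+1}=\BB_\xi\ast\dot\QQ$. For $c\in\BB_{\xi+1}$ put $\rho_\xi(c)=\Qp{c/\dot G_\xi\notin\dot I}$, and $\rho_\eta(c)=\rho_\eta(\rho_\xi(c))$ for $\eta<\xi$. In both cases $\QQ$ is in $\SSP$, is semiproper modulo $I$, has size less than $\kappa$, and collapses $|\BB_\xi|$ and $|\xi|$. So the recursion continues.

By Theorem~\ref{thm:iteration}, $\BB_\kappa\leq_\SSP\BB_\xi$ for all $\xi$. Every cardinal below $\kappa$ is collapsed, so Proposition~\ref{prop:tail} gives (1).

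For (2), assume that $V[G]\models\Diamond\phi(a)$. By Proposition~\ref{prop:tail}, $\phi$ and a name for $a$ are treated at some stage $\xi$. Since $V[G]$ is an $\SSP$ extension of $V[G_{\xi+1}]$, we have $V[G_{\xi+1}]\models\Diamond\phi(a)$.

Suppose that Case~2 occurred in $V[G_\xi]$. Then there are a condition $p$ and a name $\dot\DD$ for an algebra in $\SSP$ such that $\CC=(\Coll(\omega_1,2^\nu)\res p)\ast\dot\DD$ forces $\phi(a)$. This $\CC$ belongs to $D$, and by Lemma~\ref{lem:collapse} it witnesses Case~1, a contradiction. So Case~1 occurred, and $V[G_{\xi+1}]\models\phi(a)$.
\end{proof}

\subsection{Iterated resurrection}

\begin{theorem}[$\MK$]\label{thm:main}
Let $\kappa$ be an inaccessible limit of $\Tr$-strong cardinals, and let $\BB\in\SSP\cap V_\kappa$. Then some $\CC\leq_\SSP\BB$ forces $\kappa=\omega_2$ and $\MP(\SSP)$. If there are class many such cardinals $\kappa$, then $\CC$ also forces $\RA_\infty(\SSP)$.
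\end{theorem}
\begin{proof}
Let $\CC=\BB_\kappa$ be given by Theorem~\ref{thm:recurrence}. If $V[G]\models\Diamond\Box\phi(a)$ with $a\in H_{\omega_2}^{V[G]}$, then $V[G_\xi]\models\Box\phi(a)$ for some $\xi$. As $V[G]$ is an $\SSP$ extension of $V[G_\xi]$, it satisfies $\phi(a)$. If there are class many such $\kappa$, then the algebras forcing $\MP(\SSP)$ are dense, and Corollary~\ref{cor:ra} applies.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Lemma~\ref{lem:woodin}, $V_{\delta+1}$ is a model of $\MK$ with class many inaccessible limits of $\Tr$-strong cardinals. Apply Theorem~\ref{thm:main} in this model to obtain $\CC\in V_\delta$. In an extension by $\CC$ the cardinal $\delta$ is inaccessible, and the new $V_{\delta+1}$ is the generic extension of the old one. So it satisfies $\MK+\RA_\infty(\SSP)+\MP(\SSP)$. In particular, $\ZFC$ with a Woodin cardinal proves that this theory is consistent.
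\end{proof}

\begin{corollary}\label{cor:mp}
If $\ZFC+$``$\ON$ is Woodin'' is consistent, then so is $\ZFC$ with the scheme $\MP(\SSP)$.
\end{corollary}
\begin{proof}
To force finitely many instances of the scheme, the proofs above need $\Tr$ only for formulae of some fixed complexity. This restriction of $\Tr$ is definable. The conclusion follows from Lemma~\ref{lem:woodin} and compactness.
\end{proof}

\subsection{Bounded forcing axioms}

\begin{theorem}[$\ZFC$]\label{thm:bmm}
Let $\kappa$ be an inaccessible limit of strong cardinals. Then some $\CC\in\SSP$ forces $\kappa=\omega_2$ and $\BMM^{++}$. If there are class many Woodin cardinals, then $\CC$ also forces $(*)$.
\end{theorem}
\begin{proof}
Let $\CC=\BB_\kappa$ be given by the first version of Theorem~\ref{thm:recurrence}. For a $\Sigma_1$ formula $\sigma$, let $\phi(a)$ say that $(H_{\omega_2},\in,\NS_{\omega_1})\models\sigma(a)$. This is a $\Sigma_2$ statement, and once true it remains true in $\SSP$ extensions. If it can be forced over $V[G]$ by an algebra in $\SSP$, then it holds in some $V[G_\xi]$, and hence in $V[G]$. This is $\BMM^{++}$.

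Assume now that there are class many Woodin cardinals. This remains true in $V[G]$. We use the following theorem of Asper\'o and Schindler \cite[Sec.~2]{AS}: if there are class many Woodin cardinals, then $(*)$ holds iff for every set of reals $A\in L(\mathbb R)$ and every $\SSP$ extension $V[H]$,
\[
(H_{\omega_2},\in,\NS_{\omega_1},A)\prec_1(H_{\omega_2}^{V[H]},\in,\NS_{\omega_1}^{V[H]},A^{V[H]}).
\]
Here $A^{V[H]}$ is the canonical extension of the universally Baire set $A$.

Under the same hypothesis, in every generic extension $\mathbb R^\sharp$ exists and is universally Baire, and its canonical extension to a further generic extension is the $\mathbb R^\sharp$ of that model (see \cite[Ch.~3]{La}). Each set of reals in $L(\mathbb R)$ is a section of $\mathbb R^\sharp$ at a formula and a real. So it suffices to verify the displayed relation in $V[G]$ for $A=\mathbb R^\sharp$. The statement $(H_{\omega_2},\in,\NS_{\omega_1},\mathbb R^\sharp)\models\sigma(a)$ is again $\Sigma_2$, and it persists to $\SSP$ extensions. The argument of the first paragraph therefore applies.
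\end{proof}

Both hypotheses of Theorem~\ref{thm:bmm} hold in $V_\delta$ when $\delta$ is a Woodin limit of Woodin cardinals.

\begin{corollary}\label{cor:schindler}
Assume that $\ZFC$ with a Woodin cardinal is consistent. Then neither $\ZFC+\BMM^{++}$ nor $\MK+\RA_\infty(\SSP)+\MP(\SSP)$ proves that there is an inner model with a Woodin cardinal.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:woodin}, Theorem~\ref{thm:bmm} and the Main Theorem, $\ZFC$ with a Woodin cardinal proves the consistency of both theories. If one of them yielded an inner model with a Woodin cardinal, then $\ZFC$ with a Woodin cardinal would prove its own consistency. This contradicts G\"odel's second incompleteness theorem.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:open}

Since $\RA_1(\SSP)$ implies $\BMM$ \cite[Sec.~3]{AV}, Schindler's theorem and our results place every axiom $\RA_\alpha(\SSP)$ with $\alpha\geq1$, and $\RA_\infty(\SSP)$, between a strong cardinal and a Woodin cardinal. We have not determined their exact strength. The following observation suggests that some definable form of Woodinness is needed.

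\begin{proposition}
Assume $\RA_1(\SSP)$. Then every dense family of stationary subsets of $\omega_1$ which is definable over $H_{\omega_2}$ with parameters has a predense subfamily of size at most $\omega_1$.
\end{proposition}
\begin{proof}
Let $A$ be such a family, and let $A_0\subseteq A$ be a maximal antichain modulo $\NS_{\omega_1}$. The sealing forcing of \cite{FMS} is in $\SSP$. It adds an enumeration of $A_0$ in type $\omega_1$ whose diagonal union contains a club. Pass to a further $\SSP$ extension $V[G]$ with $H_{\omega_2}\prec H_{\omega_2}^{V[G]}$. The members of $A_0$ still satisfy the definition of $A$ there. So $H_{\omega_2}^{V[G]}$ contains an $\omega_1$-sequence of sets satisfying this definition whose diagonal union contains a club. By elementarity, so does $H_{\omega_2}$.
\end{proof}

If resurrection is required for $H_{\omega_2}$ with an arbitrary predicate, as in the boldface axioms of \cite{HJ2}, the same proof shows that $\NS_{\omega_1}$ is saturated. This gives an inner model with a Woodin cardinal \cite{JS}. Hence the Main Theorem cannot be extended to the boldface axioms.

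\begin{question}
Is $\ZFC+\MP(\SSP)$ equiconsistent with $\ZFC+$``$\ON$ is Woodin''? Does $\RA_\omega(\SSP)$ yield an inner model of this scheme?
\end{question}

For $\BMM$ the gap is narrower. Our construction uses a new strong cardinal at every step, while the known lower bound provides only one.

\begin{question}
Is $\BMM$ equiconsistent with an inaccessible limit of strong cardinals?
\end{question}

\end{document}
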